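\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\GG}{{\Gamma}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\arccot}{\operatorname{arccot}}
\newcommand{\proofend}{$\Box$\bigskip}
\def\proof{\paragraph{Proof.}}

\begin{document}

\title{On cross-ratios of Jacobi fields, mean volumes of balls,
and the Blaschke conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{A curve and its shifts}

We recall Tabachnikov's description \cite{Tab1} of the B\"acklund
transformation of the KdV equation. Consider star-shaped plane curves with
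$[\GG,\GG']=1$ and $\GG(t+\pi)=-\GG(t)$ that make half a turn on $[0,\pi]$; the
bracket is the determinant. Two such {\it centro-affine} curves $\GG,\Delta$ are
B\"acklund related if $c=[\GG,\Delta]$ is constant. For their projections
$\gamma,\delta$ to the projective line, this means that the infinitesimal
cross-ratio
\begin{equation}\label{cross}
\frac{\gamma'\delta'}{(\delta-\gamma)^2}=\frac1{c^2}
\end{equation}
is constant. The method of \cite{Tab1} is to write $\Delta=a\GG+c\GG'$, to read
the normalization of $\Delta$ as a differential equation for the coefficients,
and to integrate over the period, which removes total derivatives.

Let us make a similar computation for the shifts $\Delta(t)=\GG(t+r)$, $0<r<\pi$, allowing
$c$ to depend on $t$. The normalization reads $ac_r-ca_r=1$, and differentiating
$c=[\GG,\Delta]$ gives $a=c_r-c_t$. Hence
$\partial_r(\partial_r-\partial_t)\log c=-c^{-2}$. If $\langle\cdot\rangle$ is
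the mean over $t$, then $g(r)=\langle\log c\rangle$ satisfies
\begin{equation}\label{scalar}
g''=-\langle c^{-2}\rangle\le -e^{-2g},
\end{equation}
with equality exactly when $\GG$ is B\"acklund related to its shift.

We extend (\ref{scalar}) to matrix Hill equations, in particular to the Jacobi
equation of a closed Riemannian manifold $M$. The outcome, Theorem \ref{main},
is a volume comparison whose assumptions concern conjugate points instead of
curvature. It is sharp on every compact rank one symmetric space (CROSS), that
is, on the round spheres, on the real, complex and quaternionic projective
spaces, and on the Cayley plane. It applies to the following three problems.

\paragraph{Mean areas of triangles.}
Conjecture 3 of \cite{Tab2} asserts that the mean of $[\GG(t),\GG(t+\alpha)]$ is
at least $\sin\alpha$, with equality only for central ellipses. It is shown there
that ellipses are local minima. We prove the conjecture, even for the geometric
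mean (Corollary \ref{areal}).

\paragraph{Volumes of balls.}
By Berger's isoembolic inequality \cite{Ber}, which rests on the Berger--Kazdan
inequality \cite{BK}, the round sphere has the least volume for a given
injectivity radius. Berger also conjectured that a ball of radius
$r\le\inj(M)/2$ has at least the volume of the round hemisphere of intrinsic
radius $r$; see \cite{Cr3,CS}. Croke \cite{Cr1} bounded the mean volume of balls
from below by a multiple of $r^{\dim M}$. We find the sharp bound for the mean
volume at every radius up to $\inj(M)$, which proves Berger's conjecture on
average (Corollary \ref{balls}). We also obtain, for each CROSS, an isoembolic
inequality of which it is the only extremal (Theorem \ref{embolic}).

\paragraph{Blaschke manifolds.}
The Blaschke conjecture asserts that a closed manifold whose injectivity radius
equals its diameter is a CROSS. Green \cite{Gr} proved it for surfaces. Berger,
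Kazdan, Weinstein and Yang proved it for manifolds modeled on spheres and real
projective spaces \cite{Bes,We,Ya1}. For the other models, the survey \cite{McK}
records results on topology and volume, but not the isometry. We prove the
conjecture for all models (Theorem \ref{blaschke}). I have not seen another
proof, although I cannot exclude that one was announced very recently. Here the
conjecture follows from the equality case of Theorem \ref{embolic}, which
assumes nothing about the diameter or about closed geodesics.

\section{Matrix Hill equations and their cross-ratios}

Consider the equation $J''+R(t)J=0$, where $R(t)$ is a smooth symmetric
$m\times m$ matrix. Let $A(s,t)$ be its matrix solution in the variable $t$ with
$$
A(s,s)=0,\qquad A_t(s,s)=I,
$$
and let $\sigma_1(s,t)\ge\dots\ge\sigma_m(s,t)$ be the singular values of
$A(s,t)$. A point $t\neq s$ is {\it conjugate} to $s$ if $A(s,t)$ has a kernel.
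The dimension of the kernel is the multiplicity, and conjugate points are always
counted with multiplicities. For a centro-affine curve, $m=1$ and
$A(s,t)=[\GG(s),\GG(t)]$.

\begin{lemma}\label{liouville}
Where $A$ is invertible,
$\ \partial_s\partial_t\log|\det A|=\sum_i\sigma_i^{-2}$.
\end{lemma}

\proof
Both $A$ and $A_s$ solve the equation in $t$, and $A_s(s,s)=-I$. Wronskians do
not depend on $t$, so
$$
A^TA_t=A_t^TA,\qquad A^TA_{st}-A_t^TA_s=I.
$$
Thus $U=A_tA^{-1}$ is symmetric, and
$$
U_s=A^{-T}(A^TA_{st}-A_t^TA_s)A^{-1}=A^{-T}A^{-1}.
$$
Take the trace and use $\tr U=\partial_t\log|\det A|$.
\proofend

Put $Y(t)=A(0,t)$, and let $Z$ be the solution with $Z(0)=I$, $Z'(0)=0$. The
fundamental matrix is symplectic, so $YZ^T=ZY^T$ and $Y'Z^T-Z'Y^T=I$. It follows
that $A(s,t)=Y(t)Z(s)^T-Z(t)Y(s)^T$. Where $Y$ is invertible, the matrix
$S=-Y^{-1}Z$ is therefore symmetric, and
\begin{equation}\label{S}
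S'=Y^{-1}Y^{-T},\qquad Y(t)^{-1}A(s,t)Y(s)^{-T}=S(t)-S(s).
\end{equation}
The curve $S$ replaces the projective curve $\gamma$. By (\ref{S}), the numbers
$\sigma_i^{-2}$ are the eigenvalues of
$$
S'(s)\,(S(t)-S(s))^{-1}\,S'(t)\,(S(t)-S(s))^{-1},
$$
the matrix version of (\ref{cross}).

\paragraph{Removing conjugate points.}
For the rest of this section, assume that $(0,\pi)$ contains at most $d$ points
conjugate to $0$, where $d<m$. Set $k=m-d$. These points are poles of $S$, and
we get rid of them by passing to a $k\times k$ block.

\begin{lemma}\label{reduce}
There is a smooth positive definite $k\times k$ matrix $Q(\tau)$ on $(0,\pi)$,
satisfying $C^{-1}I\le Q(\tau)\le C(\sin\tau)^{-2}I$ for some constant $C$, such
that
$$
\sigma_1(s,t)\cdots\sigma_k(s,t)\ \ge\
\frac{\det\int_s^tQ(\tau)\,d\tau}{\sqrt{\det Q(s)\det Q(t)}},
\qquad 0<s<t<\pi .
$$
\end{lemma}

\proof
Let $\tau_0\in[0,\pi]$, and let $\Pi$ be the orthogonal projection on
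$\ker Y(\tau_0)$. The matrix
$$
\widetilde Y(\tau)=\frac{Y(\tau)\Pi}{\tau-\tau_0}+Y(\tau)(I-\Pi)
$$
is smooth. We claim that it is invertible at $\tau_0$. Suppose that
$Y'(\tau_0)\Pi\xi+Y(\tau_0)(I-\Pi)\xi=0$. The two terms are orthogonal, because
$Y^TY'$ is symmetric, so both vanish. The second gives $(I-\Pi)\xi=0$. The first
shows that the solution $Y\Pi\xi$ has zero Cauchy data at $\tau_0$, so
$\Pi\xi=0$. This proves the claim. Hence, near $\tau_0$,
\begin{equation}\label{pole}
Y(\tau)^{-1}=\left(\frac{\Pi}{\tau-\tau_0}+I-\Pi\right)\widetilde Y(\tau)^{-1}.
\end{equation}

The kernels of $Y(\tau)$, $0<\tau<\pi$, span a space of dimension at most $d$.
Choose an $m\times k$ matrix $E$ whose columns are orthonormal and orthogonal to
this space. By (\ref{pole}), the matrix $W=Y^{-T}E$ extends smoothly to
$(0,\pi)$. Set $Q=W^TW$. Formula (\ref{pole}) at $\tau_0=0$ and $\tau_0=\pi$
gives the upper bound on $Q$, and the identity $Y^TW=E$ gives the lower bound.

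The matrix $E^TSE=-W^TZE$ is also smooth on $(0,\pi)$. By (\ref{S}) and
continuity, its derivative is $Q$, and
$$
W(t)^TA(s,t)W(s)=\int_s^tQ(\tau)\,d\tau .
$$
The columns of $WQ^{-1/2}$ are orthonormal. So the fraction in the statement is
a $k\times k$ minor of $A(s,t)$ with respect to two orthonormal bases, and such
a minor is at most $\sigma_1\cdots\sigma_k$.
\proofend

Set
$$
P(s,t)=\sum_{i\le k}\log\frac{\sigma_i(s,t)}{\sin(t-s)} .
$$
We integrate $P$ over the pairs of points exchanged by a projective involution.
For $0<\lambda\le1$ and $0<\theta<\pi/2$, define $s_\theta<t_\theta$ in
$(0,\pi)$ by
$$
\cot s_\theta=\lambda\cot\theta,\qquad \cot t_\theta=-\lambda\tan\theta .
$$
Then
\begin{equation}\label{length}
\cot(t_\theta-s_\theta)=b\sin2\theta,\qquad b=\frac{1-\lambda^2}{2\lambda}.
\end{equation}
Note that $b$ takes all values in $[0,\infty)$, and that
$t_\theta-s_\theta\le\pi/2$.

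\begin{lemma}\label{window}
For every $\lambda\in(0,1]$, one has
$\ \int_0^{\pi/2}P(s_\theta,t_\theta)\,d\theta\ge0$.
\end{lemma}

\proof
Use the coordinate $z=-\cot\tau$, and set $q(z)=Q(\tau)\sin^2\tau$ and
$f=\log\det q$. The bounds on $Q$ give $|f(z)|\le C\log(2+|z|)$. Let $x=-\cot s$
and $y=-\cot t$. Then $Q\,d\tau=q\,dz$ and $\sin(t-s)=(y-x)\sin s\sin t$.
Lemma \ref{reduce} and the concavity of $\log\det$ yield
\begin{equation}\label{jensen}
P(s,t)\ \ge\ \frac1{y-x}\int_x^yf(z)\,dz-\frac{f(x)+f(y)}2 .
\end{equation}

Substitute $x=-\lambda\cot\theta$, $y=\lambda\tan\theta$ and integrate in
$\theta$. A change of variables gives
$$
\int_0^{\pi/2}\frac{f(x)+f(y)}2\,d\theta
=\int_\R\frac{\lambda f(z)}{2(\lambda^2+z^2)}\,dz .
$$
In the first term on the right of (\ref{jensen}), a value $f(z)$ with $z>0$
receives the total weight
$$
\int_{\arctan(z/\lambda)}^{\pi/2}\frac{\sin\theta\cos\theta}{\lambda}\,d\theta
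=\frac{\lambda}{2(\lambda^2+z^2)},
$$
and the case $z<0$ is symmetric. The integrals converge absolutely, so the two
terms cancel.
\proofend

\begin{remark}
{\rm For $m=1$, Lemma \ref{liouville} is Liouville's classical formula; for
matrix cross-ratios, see \cite{AZ}. Lemma \ref{reduce} is a symplectic reduction,
known in Riemannian geometry as Wilking's transverse Jacobi equation \cite{Wi}.
The use of (\ref{S}) together with Jensen's inequality, with weights that cancel
the linear terms, is due to Berger and Kazdan \cite{BK}. Their weights depend on
$t-s$ only, which corresponds to $\lambda=1$. We shall need all values of
$\lambda$.}
\end{remark}

\section{Averaging over shifts and the comparison theorem}

Let $X$ be a closed manifold with a smooth flow $\phi_t$ that preserves a smooth
positive probability measure, and let $\langle\cdot\rangle$ denote the mean over
$X$. Suppose that we are given a Euclidean vector bundle of rank $m$ over $X$, an
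isometric lift of the flow to this bundle, and a field $R$ of symmetric
operators, all smooth. The lift trivializes the bundle along the orbit of a point
$v$. This gives a matrix Hill equation with potential $R_v(t)$, and the singular
values of $A_v(s,t)$ are those of $A_{\phi_sv}(0,t-s)$.

We need two examples. The first is a periodic Hill equation, with $X$ a circle.
The second is the equation of normal Jacobi fields on a closed manifold
$M^{m+1}$. There $X$ is the unit tangent bundle with the geodesic flow and the
Liouville measure, and the lift is parallel transport. Averaging the Riccati
equation over this flow goes back to Hopf \cite{Ho} and Green \cite{Gr}.

Fix an integer $0\le d\le m$, set $k=m-d$, and assume that, for every $v\in X$,
\begin{enumerate}
\item[(i)] no point of $(0,\pi/2)$ is conjugate to $0$;
\item[(ii)] at most $d$ points of $(0,\pi)$ are conjugate to $0$.
\end{enumerate}
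If $d=m$, condition (ii) is not used and may be omitted.

Our model is the constant potential with eigenvalues $1$ and $4$ of
multiplicities $k$ and $d$. For $0<r<\pi/2$, its singular values are
$$
w_i(r)=\sin r\quad(i\le k),\qquad w_i(r)=\sin r\cos r\quad(i>k).
$$
Put $\xi_i(v,r)=\log(\sigma_i(0,r)/w_i(r))$ and
$g(r)=\langle\log\det A_v(0,r)\rangle$, and define
$$
G=\Big\langle\sum_{i\le m}\xi_i\Big\rangle,\qquad
K=\Big\langle\sum_{i\le k}\xi_i\Big\rangle,\qquad
D=\Big\langle\sum_{i\le m}\frac{e^{-2\xi_i}-1+2\xi_i}{w_i^2}\Big\rangle .
$$
The function $G=g-\log(\sin^mr\cos^dr)$ is smooth on $(0,\pi/2)$, and $D$ is
continuous and nonnegative. Since $A_v(0,r)=rI+O(r^3)$, all $\xi_i$ tend to zero
uniformly as $r\to0$. If $k>0$, then $\sigma_k(0,\pi/2)>0$ by (ii). Hence
$\xi_1,\dots,\xi_k$ are continuous on $X\times[0,\pi/2]$, and $K$ is continuous
on $[0,\pi/2]$.

\begin{lemma}\label{ode}
One has
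\begin{equation}\label{Geq}
-G''+\frac{2G}{\sin^2r\cos^2r}=\frac{2K}{\cos^2r}+D .
\end{equation}
Moreover, $G(r)\ge m\log(\pi/2-r)-C$ near $\pi/2$.
\end{lemma}

\proof
The mean of $\log\det A_v(s,t)$ is $g(t-s)$. So Lemma \ref{liouville} gives
$-g''=\langle\sum\sigma_i^{-2}\rangle$. Also $-(\log w_i)''=w_i^{-2}$. Therefore
$$
-G''=\Big\langle\sum_i\frac{e^{-2\xi_i}-1}{w_i^2}\Big\rangle
=D-\frac{2K}{\sin^2r}-\frac{2(G-K)}{\sin^2r\cos^2r},
$$
which is (\ref{Geq}).

By Jensen's inequality, $\eta=-g/m$ satisfies $\eta''\ge e^{2\eta}$. If
$\eta'(r)\ge0$, then $(\eta')^2\ge e^{2\eta}-e^{2\eta(r)}$ on $(r,\pi/2)$, and so
$$
\frac\pi2-r\ \le\ \int_{\eta(r)}^\infty\frac{dx}{\sqrt{e^{2x}-e^{2\eta(r)}}}
=\frac\pi2\,e^{-\eta(r)} .
$$
By convexity, either this applies to all $r$ near $\pi/2$, or $\eta$ decreases
everywhere. In both cases $g\ge m\log(\pi/2-r)-C$ near $\pi/2$. Finally,
$G\ge g$.
\proofend

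The homogeneous equation corresponding to (\ref{Geq}) has the solution
$$
\psi(r)=1+(\pi-2r)\cot2r,
$$
as one checks by differentiation. In terms of $u=\cot r$,
\begin{equation}\label{h}
\psi=1-\frac{1-u^2}{u}\arctan u=u^2h(u),\qquad
h(u)=\int_0^1\frac{1+x^2}{1+u^2x^2}\,dx .
\end{equation}
Thus $\psi$ is positive on $(0,\pi/2)$, tends to infinity at $0$, and is
asymptotic to $\frac43(\pi/2-r)^2$ at $\pi/2$.

We do not claim that $K\ge0$. The following weaker property suffices.

\begin{lemma}\label{positive}
For $0<r<\pi/2$, one has
$$
N(r):=2\int_r^{\pi/2}\frac{\psi(\rho)K(\rho)}{\cos^2\rho}\,d\rho\ \ge\ 0 .
$$
\end{lemma}

\proof
If $k=0$, then $K=0$. Let $k>0$, and set $\kappa(u)=K(\arccot u)$ for $u\ge0$.
The mean of $P(s,t)$ over $X$ is $K(t-s)$. Averaging Lemma \ref{window} and using
(\ref{length}), we obtain
$$
\int_0^\pi\kappa(b\sin\theta)\,d\theta\ge0\qquad\text{for all } b\ge0 .
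$$
By Archimedes' theorem, the height is uniformly distributed on a hemisphere.
Hence, for $u>0$,
$$
F(u):=\int_0^u\kappa(x)\,dx=\frac u{2\pi}\int_0^\pi\!\!\int_0^\pi
\kappa(u\sin\varphi\sin\theta)\sin\varphi\,d\theta\,d\varphi\ \ge\ 0 .
$$
The function $h$ in (\ref{h}) is positive and decreasing. With $u=\cot r$, it
follows that
$$
\frac12N(r)=\int_0^uh(x)\kappa(x)\,dx=h(u)F(u)-\int_0^uh'(x)F(x)\,dx\ \ge\ 0 .
$$
\proofend

We can now prove the main result.

\begin{theorem}\label{main}
Under assumptions {\rm (i)} and {\rm (ii)}, for every $r\in(0,\pi/2)$,
$$
\langle\log\det A_v(0,r)\rangle\ \ge\ \log(\sin^mr\cos^dr).
$$
Equality holds for some $r$ if and only if every potential $R_v(t)$ is constant
in $t$ and has the eigenvalues $1$ and $4$ with multiplicities $m-d$ and $d$.
\end{theorem}

\proof
Define $\beta$ by
\begin{equation}\label{beta}
\psi^2\,(G/\psi)'=N+\beta .
\end{equation}
The derivative of the left hand side is $\psi G''-\psi''G$. So (\ref{Geq}) gives
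$\beta'=-\psi D\le0$.

We claim that $\beta\ge0$. Otherwise, since $\beta$ is nonincreasing and $N$
tends to $0$ at $\pi/2$, the right hand side of (\ref{beta}) is less than a
negative constant near $\pi/2$. Write $\eps=\pi/2-r$. For small $\eps$ and some
positive constants $c_j$, we get successively
$$
(G/\psi)'\le-c_1\eps^{-4},\qquad G/\psi\le-c_2\eps^{-3},\qquad
G\le-c_3\eps^{-1}.
$$
This contradicts the lower bound in Lemma \ref{ode}.

By the claim and Lemma \ref{positive}, the function $G/\psi$ is nondecreasing.
It tends to $0$ as $r\to0$. Hence $G\ge0$, which is the desired inequality.

Suppose that $G(r_0)=0$. Then $G=0$ on $(0,r_0)$. Both terms on the right of
(\ref{beta}) are nonnegative, so $\beta=0$, and hence $D=0$, on this interval.
Thus $\sigma_i(0,r)=w_i(r)$ for all $i$, all $v$, and all $r<r_0$. Since
$$
A_v(0,r)^TA_v(0,r)=r^2I-\frac{r^4}3R_v(0)+O(r^5),
$$
the eigenvalues of $R$ are as stated at every point of $X$.

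It remains to see that $R_v(t)$ is constant. This is clear if $k=0$, so let
$k>0$ and fix $r<r_0$. The vectors $e$ with $|Y(r)e|=|e|\sin r$ form a
$k$-dimensional space. Take a unit vector $e$ in this space, and set $J=Ye$.
Since $R\ge I$, the Riccati comparison theorem gives
$U=Y'Y^{-1}\le(\cot t)I$ on $(0,r]$. Therefore
$$
\left(\log\frac{|J|}{\sin t}\right)'=\frac{UJ\cdot J}{|J|^2}-\cot t\ \le\ 0 .
$$
The logarithm vanishes at both ends of $(0,r)$, so equality holds throughout.
Then $J$ lies in the kernel of the nonnegative matrix $(\cot t)I-U$, that is,
$J'=J\cot t$. Hence $J=e\sin t$, and $R_v(t)e=e$ on $[0,r]$. On the orthogonal
complement of these vectors $e$, the operator $R_v(t)$ must be $4I$. So $R_v$ is
constant on $[0,r]$. As $v$ is arbitrary, it is constant on $\R$.

Conversely, such a potential has the singular values $w_i$, and equality holds.
\proofend

The case $m=d=1$ settles the conjecture from \cite{Tab2}.

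\begin{corollary}\label{areal}
For every smooth centro-affine curve $\GG$ and every $\alpha\in(0,\pi)$,
$$
\frac1\pi\int_0^\pi[\GG(t),\GG(t+\alpha)]\,dt\ \ge\
\exp\left(\frac1\pi\int_0^\pi\log[\GG(t),\GG(t+\alpha)]\,dt\right)\ \ge\
\sin\alpha .
$$
Each of the two means equals $\sin\alpha$ if and only if $\GG$ is a central
ellipse.
\end{corollary}

\proof
One has $\GG''=p\GG$ with a $\pi$-periodic function $p$. Take $X=\R/\pi\Z$ and
$R(t)=-4p(2t)$. Then $A(s,t)=\frac12[\GG(2s),\GG(2t)]$, which is positive for
$0<t-s<\pi/2$. Theorem \ref{main} with $r=\alpha/2$ is the second inequality,
and the first one is Jensen's. Equality in the theorem means that $p=-1$. This
says that $\GG$ is a central ellipse, and then
$[\GG(t),\GG(t+\alpha)]=\sin\alpha$ for all $t$.
\proofend

\begin{remark}
{\rm It is also conjectured in \cite{Tab2} that central ellipses minimize a broad
class of areal energies $\iint\Phi([\GG(t),\GG(t+\alpha)],\alpha)\,dt\,d\alpha$.
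By Corollary \ref{areal} and Jensen's inequality, they do whenever
$\Phi(e^x,\alpha)$ is convex and increasing in $x$.}
\end{remark}

\section{Isoembolic inequalities and Blaschke manifolds}

Let $M$ be a closed connected smooth Riemannian manifold of dimension $m+1\ge2$.
Denote by $\overline V(r)$ the mean over $p\in M$ of the volume of the ball
$B(p,r)$. Let $\omega_m$ be the volume of the unit sphere $S^m$, and set
$$
V_{m,d}(r)=\omega_m\int_0^r\sin^m\rho\,\cos^d\rho\,d\rho .
$$
For $r\le\pi/2$, this is the volume of a ball in a CROSS of dimension $m+1$ and
diameter $\pi/2$. Here $d=0,1,3,7$ for the real, complex, quaternionic and Cayley
projective spaces, and $d=m$ for the sphere. We call $d$ the {\it type} of the
CROSS.

\begin{theorem}\label{embolic}
Let $\inj(M)\ge\pi/2$ and $0\le d\le m$. If $d<m$, assume that every geodesic
segment of length $\pi$ has Morse index at most $d$. Then
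$$
\overline V(r)\ge V_{m,d}(r)\qquad\text{for } 0<r\le\pi/2 .
$$
In particular, $\vol M\ge V_{m,d}(\pi/2)$. Equality holds in the last inequality
if and only if $M$ is isometric to a CROSS of type $d$ and diameter $\pi/2$.
\end{theorem}

\proof
The bound on the injectivity radius gives (i), and the Morse index theorem gives
(ii). By polar coordinates, Jensen's inequality, and Theorem \ref{main},
$$
\overline V(r)=\omega_m\int_0^r\langle\det A_v(0,\rho)\rangle\,d\rho\ \ge\
\omega_m\int_0^re^{g(\rho)}\,d\rho\ \ge\ V_{m,d}(r).
$$
Also $\vol M\ge\overline V(\pi/2)$.

If $\vol M=V_{m,d}(\pi/2)$, then equality holds in Theorem \ref{main}. So the
Jacobi operator is parallel along every geodesic, and this property characterizes
locally symmetric spaces (see \cite[Chapter 2]{Bes}). The sectional curvature is
positive, hence the universal cover $\widetilde M$ is a CROSS. The eigenvalues of
the Jacobi operator determine which one.

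If $d>0$, then $\widetilde M$ has type $d$ and diameter $\pi/2$. Its volume
equals that of $M$, so $M=\widetilde M$. If $d=0$, then $\widetilde M$ is the
unit sphere and its volume is twice that of $M$. So $M$ is the real projective
space. The converse is clear.
\proofend

The case $d=m$ needs no assumption on the index. After rescaling, it reads as
follows.

\begin{corollary}\label{balls}
If $0<r\le\ell\le\inj(M)$, then $\overline V(r)$ is at least the volume of a ball
of radius $r$ in the round sphere of intrinsic diameter $\ell$. In particular,
taking $\ell=2r$,
$$
\overline V(r)\ \ge\ \frac{\omega_{m+1}}2\left(\frac{2r}\pi\right)^{m+1}
\qquad\text{for } r\le\frac{\inj(M)}2 .
$$
\end{corollary}

\begin{remark}
{\rm Berger's conjecture asks for the last inequality for each individual ball,
and we do not prove that. If $M$ has no conjugate points, then Theorem \ref{main}
with $d=m$ applies at every scale $\ell$. Letting $\ell\to\infty$, we find that
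the mean volume of balls of any given radius in the universal cover is at least
the Euclidean one. Croke \cite{Cr2} proved the corresponding asymptotic
inequality for large radii.}
\end{remark}

\paragraph{The Blaschke conjecture.}
Suppose that the injectivity radius and the diameter of $M$ both equal $\pi/2$.
We use three published facts about such manifolds; see also the survey
\cite{McK}.
\begin{enumerate}
\item[(a)] All geodesics are closed, of length $\pi$ \cite[Chapter 5]{Bes}.
\item[(b)] The number $d=\dim\ker A_v(0,\pi/2)$ does not depend on $v$. By the
Bott--Samelson theorem, there is a CROSS of dimension $m+1$ and type $d$, called
the {\it model} of $M$ \cite[Chapters 5 and 7]{Bes}.
\item[(c)] The volume of $M$ equals that of its model of diameter $\pi/2$. This
statement, the weak Blaschke conjecture, is a theorem of Weinstein, Yang and
Reznikov \cite{We,Ya1,Ya2,Re1,Re2,Re3,Re4}.
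\end{enumerate}

\begin{theorem}\label{blaschke}
A closed connected Riemannian manifold whose injectivity radius equals its
diameter is isometric, up to scale, to a compact rank one symmetric space.
\end{theorem}

\proof
In dimension one, $M$ is a circle. Otherwise, scale the diameter to $\pi/2$. No
two points of a geodesic at parameter distance less than $\pi/2$ are conjugate.
By (a), the time-$\pi$ map of the geodesic flow is the identity, so a normal
Jacobi field that vanishes at $0$ also vanishes at $\pi$. If it is nonzero, it
therefore has no zeros in $(0,\pi/2)$ or in $(\pi/2,\pi)$.

By (b), every geodesic segment of length $\pi$ thus has index $d$. By (c),
$\vol M=V_{m,d}(\pi/2)$. This is the equality case of Theorem \ref{embolic}.
\proofend

\end{document}
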